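# Degenerations and the Hom-order for modules over wild algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that over every wild algebra the Hom-order does not imply virtual degeneration, even after passing to multiples of the modules. This answers in the negative a question going back to Riedtmann. We also give an explicit counterexample of dimension 11 for the quiver with three parallel arrows. The general result follows from a stronger one: the Hom-order is undecidable already on the direct sums of finitely many fixed modules. On the way we prove that the linear rank inequalities for a fixed, sufficiently large number of subspaces are undecidable and do not follow from finitely many of them.

We work over an algebraically closed field $k$ of arbitrary characteristic. Apart from free and polynomial algebras, and unless stated otherwise, algebras and modules are finite dimensional. We put $[M,N]=\dim_k\operatorname{Hom}(M,N)$. The set of nonnegative integers is denoted by $\mathbb N$.

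## Introduction and main results

The modules of dimension vector $\mathbf d$ over an algebra $\Lambda$ form an affine variety $\operatorname{mod}_\Lambda(\mathbf d)$, whose $\operatorname{GL}(\mathbf d)$-orbits are the isomorphism classes. Closed invariant subsets of this variety are usually studied through dimensions of homomorphism spaces. For example, Bobiński's analysis [4] of the zero sets of semi-invariants over canonical algebras starts from a description of these sets by the non-vanishing of such spaces. We investigate how far conditions of this kind describe orbit closures.

For modules $M$ and $N$ with the same dimension vector one writes

- $M\le_{\deg}N$ if $N$ lies in the orbit closure of $M$ (degeneration);
- $M\le_{\mathrm{vdeg}}N$ if $M\oplus X\le_{\deg}N\oplus X$ for some module $X$ (virtual degeneration);
- $M\le_{\hom}N$ if $[X,M]\le[X,N]$ for all modules $X$ (the Hom-order).

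Each relation implies the next one. Riedtmann [19] proved that the last two coincide for representation-finite algebras, and presented an example of Carlson in which the first two differ. All three coincide for Dynkin and Euclidean quivers and for tame concealed algebras (Bongartz [5, 6]), and for representation-finite algebras (Zwara [22]).

It remained to decide whether the Hom-order always implies virtual degeneration, that is, whether failure of cancellation is the only obstacle to describing orbit closures by homomorphism spaces. This question goes back to [19] and is recorded as open in [21]. Our first result answers it.

**Theorem 1.** *Let $\Lambda$ be a wild algebra. There exist $\Lambda$-modules $M\le_{\hom}N$ such that $M^r\oplus X$ does not degenerate to $N^r\oplus X$ for any $r\ge1$ and any module $X$.*

Wildness is recalled in 4.2. Together with Bongartz's theorems we obtain the following.

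**Corollary.** *For a connected quiver without oriented cycles, the Hom-order coincides with virtual degeneration if and only if the quiver is Dynkin or Euclidean.*

Similarly, let $\Lambda$ be a canonical algebra of type $(m_1,\dots,m_n)$. The two orders coincide if $\frac1{m_1}+\dots+\frac1{m_n}>n-2$. If this sum is less than $n-2$, they differ on $\operatorname{mod}_\Lambda(p\mathbf h)$ for all large $p$, where $\mathbf h=(1,\dots,1)$: add a common semisimple summand to $M$ and $N$. We do not settle the question for arbitrary tame algebras, nor for the tubular ones.

The proof of Theorem 1 is indirect, so we also give a small example. Let $E\subset\mathbb P^2$ be a smooth cubic. For a coherent sheaf $\mathcal F$ on $E$, multiplication by the coordinates gives three maps $H^0(\mathcal F)\to H^0(\mathcal F(1))$. They form a representation $\Gamma\mathcal F$ of the quiver $\Theta$ with two vertices and three parallel arrows.

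**Theorem 2.** *Let $\mathcal L\not\simeq\mathcal O_E(1)$ be a line bundle of degree $3$, let $p,p'\in E$, and put*
$$M=\Gamma(\mathcal L(p')),\qquad N=\Gamma\mathcal L\oplus\Gamma\mathcal O_p .$$
*These representations have dimension vector $(4,7)$, and $M\le_{\hom}N$. If $M^r\le_{\mathrm{vdeg}}N^r$, then the divisor $r(p-p')$ is principal. In particular, $M\not\le_{\mathrm{vdeg}}N$ for $p\ne p'$.*

A virtual degeneration is always witnessed by a single exact sequence (see 1.1). The reason behind Theorem 1 is that the Hom-order admits no algorithmically checkable witnesses of any kind.

**Theorem 3.** *Let $\Lambda$ be a wild algebra. There exist $\Lambda$-modules $M_1,\dots,M_s$ such that the set*
$$\Big\{(\mathbf a,\mathbf b)\in\mathbb N^s\times\mathbb N^s\ \Big|\ \bigoplus_i M_i^{a_i}\le_{\hom}\bigoplus_i M_i^{b_i}\Big\}$$
*is not recursively enumerable. Moreover, no computable function of $\dim_kM$ bounds the dimensions of the modules $X$ needed to test whether $M\le_{\hom}N$.*

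In contrast, the zero sets of semi-invariants of quivers are cut out by semi-invariants of explicitly bounded degree [8].

Our last result concerns subspaces $U_1,\dots,U_n$ of a finite dimensional vector space. A *linear rank inequality* is a vector $(c_J)_{J\subset\{1,\dots,n\}}$ of real numbers such that
$$\sum_J c_J\dim\sum_{i\in J}U_i\ge0$$
for all choices of the subspaces. These vectors form a convex cone $\mathcal C_n$. It is finitely generated for $n\le5$ [9], and Kinser [14] showed that new inequalities appear for every $n\ge4$.

**Theorem 4.** *There exists $n$ such that, over every field, the set of integer points of $\mathcal C_n$ is not recursively enumerable and $\mathcal C_n$ is not semialgebraic. In particular, $\mathcal C_n$ is not finitely generated.*

The closest earlier results are those of Kühne and Yashfe [15, 16]. They concern conditional problems, in which some rank equations are assumed to hold, and the number of subspaces varies with the input.

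Several of our tools have predecessors. The encoding of products of maps by subspaces is the construction of von Staudt and Dowling, used also in [15, 16]. The use of finite quotients of the semigroup of a machine goes back to Gurevich [12]. Weighing polynomially many errors against exponentially small weights resembles the method of Mehta, Slofstra and Zhao [17] for operator positivity. Selecting an integer by a supporting line is close in spirit to Hatami and Norin [13]. The functor $\Gamma$ and its adjoint are those of Álvarez-Cónsul and King [1]. A statement like Proposition 4.2 was proved for finitely controlled wild algebras by Gregory and Prest [11].

Section 1 contains the facts on degenerations which we need and the proof of Theorem 2. In Section 2 we associate rank inequalities with a Turing machine, and in Section 3 we deduce Theorem 4. Section 4 provides the passage to an arbitrary wild algebra, which is applied in Section 5 to prove Theorems 1 and 3.

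## 1. Preliminaries on degenerations and proof of Theorem 2

**1.1.** Let $M$ and $N$ have the same dimension vector. We use two known facts.

(a) $M\le_{\hom}N$ if and only if $[M,X]\le[N,X]$ for all $X$. This follows from a formula of Auslander and Reiten (see [19]).

(b) $M\le_{\deg}N$ if and only if there is an exact sequence $0\to Z\to Z\oplus M\to N\to0$ for some module $Z$ [19, 23].

Note that $M^r\le_{\mathrm{vdeg}}N^r$ for some $r\ge1$ implies $M\le_{\hom}N$.

**1.2.** Let $x_1,x_2,x_3$ be the coordinates on $\mathbb P^2$. For a representation $X=(\xi_1,\xi_2,\xi_3\colon X_0\to X_1)$ of $\Theta$, let $LX$ be the cokernel of the map
$$X_0^3\otimes\mathcal O_E(-1)\longrightarrow (X_0\otimes\mathcal O_E)\oplus(X_1\otimes\mathcal O_E(-1))$$
given by $(x_i,-\xi_i)$ on the $i$-th summand. Directly from the definitions,
$$\operatorname{Hom}(LX,\mathcal F)\simeq\operatorname{Hom}(X,\Gamma\mathcal F).$$
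Thus $L$ is left adjoint to $\Gamma$, and so it is right exact.

**Lemma.** *If $H^1(\mathcal F(-1))=0$, then $L\Gamma\mathcal F\simeq\mathcal F$.*

*Proof.* As a sheaf on $\mathbb P^2$, $\mathcal F$ is $0$-regular in the sense of Castelnuovo and Mumford. Hence the graded module $\bigoplus_{j\ge0}H^0(\mathcal F(j))$ is generated in degree $0$ and its relations are generated in degree $1$. In particular, $H^0(\mathcal F)^3\to H^0(\mathcal F(1))$ is onto. If $W$ is its kernel, then both $\mathcal F$ and $L\Gamma\mathcal F$ are the cokernel of $W\otimes\mathcal O_E(-1)\to H^0(\mathcal F)\otimes\mathcal O_E$. ∎

**1.3.** We prove Theorem 2. Put $\mathcal M=\mathcal L(p')$ and $\mathcal N=\mathcal L\oplus\mathcal O_p$. The Riemann–Roch theorem gives the dimension vectors and shows that Lemma 1.2 applies to $\mathcal M$ and $\mathcal N$.

Let $\mathcal X$ be a coherent sheaf on $E$ and $\mathcal X'$ its quotient by the torsion subsheaf. The sequence $0\to\mathcal L\to\mathcal M\to\mathcal O_{p'}\to0$ gives
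$$[\mathcal X,\mathcal M]=[\mathcal X',\mathcal M]\le[\mathcal X',\mathcal L]+\operatorname{rk}\mathcal X'\le[\mathcal X,\mathcal L]+[\mathcal X,\mathcal O_p].$$
Taking $\mathcal X=LX$ we get $M\le_{\hom}N$.

Now assume that $M^r\oplus X\le_{\deg}N^r\oplus X$. Applying $L$ to the sequence from 1.1(b), and denoting by $\mathcal K$ the kernel of the first map, we obtain an exact sequence
$$0\to\mathcal K\to LZ\to LZ\oplus\mathcal M^r\oplus LX\to\mathcal N^r\oplus LX\to0 .$$
In the Grothendieck group of $E$, the class of $\mathcal K$ is $r$ times the difference of the classes of $\mathcal O_p$ and $\mathcal O_{p'}$. So $\mathcal K$ has rank $0$ and degree $0$, which forces $\mathcal K=0$. Taking determinants, we see that $\mathcal O_E(r(p-p'))$ is trivial. ∎

## 2. Turing machines and rank inequalities

In this section and the next one the field is arbitrary. We fix a recursively enumerable set $S\subset\mathbb N$ whose complement is not recursively enumerable. The constants implied by $O(\cdot)$ depend only on the machine chosen below.

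**2.1.** Choose a deterministic Turing machine which halts on the input $a^m$ exactly when $m\in S$, and which never prints the letter $a$. Following Post [18], we regard it as a rewriting system.

Its finite alphabet consists of *state letters*, among them the initial state $q$, and *tape letters*, among them $a$ and the end markers $\rhd$, $\lhd$. There are finitely many rules $\ell\to\ell'$. In each rule both words contain exactly one state letter, $|\ell'|\le|\ell|+1$, and $a$ occurs in $\ell'$ no more often than in $\ell$.

Starting from
$$w_0=\rhd\, q\,a^m\lhd$$
we obtain words $w_0,w_1,\dots$, to each of which at most one rule applies. This sequence is finite if and only if $m\in S$. We have $|w_t|\le m+t+3$.

**2.2.** Let $Q$ be the quiver with vertices $0,1,2$ and the following arrows:

- at $2$, a loop for each letter, and loops $\pi_{\rho,i}$, $\theta_{\rho,i}$ for each rule $\rho$ and $i=1,2$;
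- loops $b,e$ at $0$, and arrows $\iota,\kappa\colon0\to2$;
- loops $x,y,z$ at $1$, and arrows $g\colon0\to1$, $f\colon1\to0$.

Paths are composed like maps. For each tape letter $c$, each rule $\rho=(\ell\to\ell')$ and $i,j\in\{1,2\}$, consider the relations
$$\pi_{\rho,i}\,c=c\,\pi_{\rho,i},\qquad \theta_{\rho,i}\,c=c\,\theta_{\rho,i},\qquad \pi_{\rho,i}\,\ell'\,\theta_{\rho,j}=\delta_{ij}\,\ell.\tag{1}$$
Consider also the relations
$$\iota b=a\iota,\qquad \iota e=\lhd\,\kappa,\tag{2}$$
$$fg=1,\quad xg=0,\quad fy=0,\quad xy=z,\quad zy=yz,\quad zg=gb.\tag{3}$$

Let $X$ be a representation of $Q$, which need *not* satisfy these relations. We use the same symbol for a path and the corresponding linear map. Put
$$D(X)=\sum\operatorname{rk}(u-u')+\dim\big(\operatorname{Ker}b\cap\operatorname{Ker}(\rhd q\iota)\big)+\dim X_0/(\operatorname{Im}b+\operatorname{Im}e),$$
where the sum runs over all relations $u=u'$ in (1)–(3). If a path $v$ is transformed into $v'$, a path or zero, by $t$ applications of the relations, then
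$$\operatorname{rk}(v-v')\le t\,D(X).\tag{4}$$
Finally, for $m\in\mathbb N$ put
$$P_m(X)=(2m+3)\dim X_0-m(m+2)\dim\operatorname{Ker}b-2\dim X_1 .$$

The aim of this section is the following.

**Proposition.** *There is a positive integer $C$ with the following properties.*

1. *If $m\notin S$, then $P_m(X)\le C(m+1)^4D(X)$ for every representation $X$ of $Q$.*
2. *If $m\in S$, then $P_m(X)=1$ and $D(X)=0$ for some representation $X$ of $Q$.*

**2.3.** The relations (1) double the rank in each step of the computation, up to an error which grows only linearly.

**Lemma.** *If $m\notin S$, then $\operatorname{rk}w_0\le4(m+5)D(X)$ for every $X$.*

*Proof.* Write $w_t=u\ell v$ and $w_{t+1}=u\ell'v$ for a rule $\rho=(\ell\to\ell')$. The words $u$ and $v$ consist of tape letters. Hence at most $m+t+4$ applications of (1) transform $\pi_{\rho,i}w_{t+1}\theta_{\rho,j}$ into $\delta_{ij}w_t$.

The $2\times2$ block matrix $(\pi_{\rho,i}w_{t+1}\theta_{\rho,j})$ factors through $w_{t+1}$. By (4),
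$$2\operatorname{rk}w_t\le\operatorname{rk}w_{t+1}+4(m+t+4)D(X).$$
Divide by $2^{t+1}$ and sum over $t\ge0$. Since $\operatorname{rk}w_t\le\dim X_2$ for all $t$, we get
$$\operatorname{rk}w_0\le4D(X)\sum_{t\ge0}\frac{m+t+4}{2^{t+1}}=4(m+5)D(X).\qquad∎$$

**2.4.** The relations (2) and (3) move the dependence on $m$ from the word $w_0$ into the coefficients.

**Lemma.** *For all $m$ and $X$ we have $P_m(X)\le\operatorname{rk}w_0+O((m+1)^4)D(X)$.*

*Proof.* Write $D=D(X)$ and $r_j=\operatorname{rk}b^j$. For $i,j\ge1$, the relations (3) transform $x^iy^jg$ into $x^{i-1}y^{j-1}gb$ in $j+1$ steps. Consequently, for $0\le i,j\le m+1$, they transform $fx^iy^jg$ into $\delta_{ij}b^j$ in $O((m+1)^2)$ steps. The block matrix $(fx^iy^jg)$ factors through $X_1$, so (4) gives
$$r_0+\dots+r_{m+1}\le\dim X_1+O((m+1)^4)D .$$
On the other hand $r_j\ge\dim X_0-j\dim\operatorname{Ker}b$, hence
$$r_m+2(r_0+\dots+r_m)\ge(2m+3)\dim X_0-m(m+2)\dim\operatorname{Ker}b .$$
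Together these inequalities yield
$$P_m(X)\le r_m-2r_{m+1}+O((m+1)^4)D.\tag{5}$$

Since $\operatorname{Im}b+\operatorname{Im}e$ has codimension at most $D$,
$$r_m\le r_{m+1}+\operatorname{rk}(b^me)+D .$$
Since $\operatorname{Ker}b\cap\operatorname{Ker}(\rhd q\iota)$ has dimension at most $D$,
$$\operatorname{rk}(b^me)\le r_{m+1}+\operatorname{rk}(\rhd q\iota b^me)+D .$$
Finally, $m+1$ applications of (2) transform $\rhd q\iota b^me$ into $w_0\kappa$. Thus $r_m-2r_{m+1}\le\operatorname{rk}w_0+(m+3)D$, and the claim follows from (5). ∎

Lemmas 2.3 and 2.4 prove the first part of Proposition 2.2.

**2.5.** For the second part we start with the vertex $2$.

**Lemma.** *If $m\in S$, then there is a finite dimensional algebra $\Pi$, generated by the loops at $2$, in which the relations (1) hold, $a^{m+1}=0$, and $w_0\ne0$.*

*Proof.* Let $w_0,\dots,w_T$ be the computation, and let $\rho_t$ be the rule leading from $w_{t-1}$ to $w_t$. Let $\mathcal W$ be the finite set of words obtained from the words
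$$\pi_{\rho_1,i_1}\cdots\pi_{\rho_t,i_t}\;w_t\;\theta_{\rho_t,i_t}\cdots\theta_{\rho_1,i_1},\qquad 0\le t\le T,\quad i_1,\dots,i_t\in\{1,2\},$$
by the commutation relations in (1). We call $t$ the level of such a word. The commutation relations keep the $\pi$'s in their order to the left of the state letter, and the $\theta$'s in their order to the right of it.

Let $w\in\mathcal W$ have level $t$, and let $\rho=(\ell\to\ell')$ be a rule. If $\ell$ is a factor of $w$, then it is a factor of $w_t$, so $t<T$ and $\rho=\rho_{t+1}$. Replacing $\ell$ by $\pi_{\rho,i}\ell'\theta_{\rho,i}$ then gives a word in $\mathcal W$ of level $t+1$.

If $\pi_{\rho,i}\ell'\theta_{\rho,j}$ is a factor of $w$, then $t\ge1$, $\rho=\rho_t$ and $i=j=i_t$. Replacing this factor by $\ell$ gives a word in $\mathcal W$ of level $t-1$.

Consider the linear functional on the free algebra which is $1$ on the words in $\mathcal W$ and $0$ on all other words. By the above, it vanishes on the ideal generated by (1). It also vanishes on the ideal spanned by the words which are not factors of any word in $\mathcal W$. Let $\Pi$ be the quotient by the sum of these two ideals. Then $\Pi$ is finite dimensional and $w_0\neq0$ in $\Pi$. No word in $\mathcal W$ contains more than $m$ letters $a$, so $a^{m+1}=0$. ∎

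**2.6.** We finish the proof of Proposition 2.2. Let $m\in S$. Take $X_2=\Pi$, with the loops acting by left multiplication.

Let $X_0$ have basis $v_0,\dots,v_m$, with $bv_j=v_{j+1}$ for $j<m$ and $bv_m=0$. Put
$$\iota v_j=a^j\lhd,\qquad ev_0=v_0,\qquad\kappa v_0=1,\qquad ev_j=\kappa v_j=0\quad(j>0).$$
Then (2) holds and $\operatorname{Im}b+\operatorname{Im}e=X_0$. Moreover, $\operatorname{Ker}b$ is spanned by $v_m$, and $\rhd q\iota v_m=w_0\ne0$.

Finally, let $X_1=\bigoplus_{j\ge0}X_0/\operatorname{Ker}b^j$. Let $g$ and $f$ be the inclusion of and the projection onto the summand with $j=0$. Let $z$ act as $b$ on each summand, and let $y$ be the natural surjection from the $j$-th summand to the $(j+1)$-st. Let $x$ be zero on the $0$-th summand, and the map induced by $b$ from the $j$-th summand to the $(j-1)$-st for $j>0$.

The relations (3) hold, so $D(X)=0$. Since $2\dim X_1=(m+1)(m+2)$,
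$$P_m(X)=(2m+3)(m+1)-m(m+2)-(m+1)(m+2)=1.\qquad∎$$

## 3. Proof of Theorem 4

**3.1.** By an *arrangement* we mean a family of subspaces of a finite dimensional space, indexed by a fixed finite set. By a *form* we mean an integer linear combination of the dimensions of sums of its members.

If $W$ and $W'$ are sums of members, then $\dim(W\cap W')$ and
$$d(W,W')=2\dim(W+W')-\dim W-\dim W'$$
are forms with nonnegative values. The function $d$ is a metric on subspaces. It satisfies $d(W+W'',W'+W'')\le d(W,W')$ and $|\dim W-\dim W'|\le d(W,W')$. Hence moving every member by a distance at most $t$ changes a given form by at most a constant times $t$.

**3.2.** Let $\mathcal P$ be the set of all paths in $Q$, trivial ones included, of length at most a fixed bound. We choose the bound so that $\mathcal P$ contains all paths occurring in the definition of $D$.

We consider arrangements with members $U_{v,i}$, for vertices $v$ and $i\in\{1,2,3\}$, and $G_{p,ij}$, for $p\in\mathcal P$ and $1\le i<j\le3$. Let $n$ be the number of members.

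A representation $X$ defines an arrangement $\mathcal U(X)$ in the space $\bigoplus_{v,i}U_{v,i}$, where $U_{v,i}$ is a copy of $X_v$. For $p\colon v\to v'$ we put
$$G_{p,ij}=\{(u,-pu)\mid u\in X_v\}\subset U_{v,i}\oplus U_{v',j},$$
and call this subspace the graph of $p$.

For paths $p,p'$ starting at $v$ we have
$$\operatorname{rk}p=\dim(G_{p,12}+U_{v,1})-\dim U_{v,1},\qquad \dim(\operatorname{Ker}p\cap\operatorname{Ker}p')=\dim(G_{p,12}\cap G_{p',13}).$$
If they also end at the same vertex, then
$$\operatorname{rk}(p-p')=\dim(G_{p,12}+G_{p',12})-\dim U_{v,1},$$
$$\dim(\operatorname{Im}p+\operatorname{Im}p')=\dim(G_{p,12}+G_{p',12}+U_{v,1})-\dim U_{v,1}.$$
Thus $D(X)$, $\dim X_0$, $\dim X_1$ and $\dim\operatorname{Ker}b$ are the values of four fixed forms on $\mathcal U(X)$.

**3.3.** Let $\varepsilon$ be the sum of the following nonnegative forms.

(i) $\sum_{v,i}\dim U_{v,i}-\dim\sum_{v,i}U_{v,i}$.

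(ii) $d(G+U',U+U')+\dim(G\cap U')$, for each $G=G_{p,ij}$ with $p\colon v\to v'$, where $U=U_{v,i}$ and $U'=U_{v',j}$.

(iii) For trivial $p$, the forms in (ii) with $U$ and $U'$ interchanged.

(iv) $\dim(G_{p,12}+G_{p',23}+G_{p'p,13})-\dim(G_{p,12}+G_{p',23})$, whenever $p'p\in\mathcal P$.

Clearly $\varepsilon(\mathcal U(X))=0$ for every $X$.

**Lemma.** *Every arrangement $\mathcal U$ can be turned into one of the form $\mathcal U(X)$, inside a subspace of the ambient space, by moving each member by a distance $O(\varepsilon(\mathcal U))$.*

*Proof.* Put $t=\varepsilon(\mathcal U)$. We make a bounded number of moves of size $O(t)$, so the forms (i)–(iv) remain $O(t)$ throughout.

By (i) we may shrink the $U_{v,i}$ so that their sum is direct. By (ii) we have $\dim G=\dim U+O(t)$. For trivial $p$ we also have $\dim G=\dim U'+O(t)$, by (iii). Hence we may shrink further, so that $\dim U_{v,i}$ does not depend on $i$.

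By (ii), $G\cap(U\oplus U')$ has codimension $O(t)$ in $G$, and $\dim(G\cap U')=O(t)$. A complement of $G\cap U'$ in $G\cap(U\oplus U')$ is therefore the graph of a map defined on a subspace of codimension $O(t)$ in $U$. Extend this map to $\xi_{p,ij}\colon U\to U'$, and replace $G$ by the graph of the extension.

The distance between the graphs of two maps is twice the rank of their difference. For trivial $p$ the kernel of $\xi_{p,ij}$ has dimension $O(t)$ by (iii), so we may assume that $\xi_{p,ij}$ is invertible. Using $\xi_{p,12}$ and $\xi_{p,23}$ for the trivial path $p$ at $v$, identify $U_{v,1},U_{v,2},U_{v,3}$ with one space $X_v$.

The form (iv) now equals $\operatorname{rk}(\xi_{p'p,13}-\xi_{p',23}\xi_{p,12})$. Taking $p$ or $p'$ trivial, we see that the three maps $\xi_{p,ij}$ agree up to rank $O(t)$. Let each arrow $\alpha$ act on $X$ by $\xi_{\alpha,13}$. Induction on the length of $p$ shows that $\xi_{p,ij}$ differs from the action of $p$ by a map of rank $O(t)$. ∎

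**3.4.** By 3.2 there are forms $\lambda'_m$ with
$$\lambda'_m(\mathcal U(X))=C(m+1)^4D(X)-P_m(X).$$
They are combinations of four fixed forms, whose coefficients are integer polynomials in $m$ of degree at most $4$. By Lemma 3.3 there is a positive integer $C'$ such that for each arrangement $\mathcal U$ some $X$ satisfies
$$|\lambda'_m(\mathcal U)-\lambda'_m(\mathcal U(X))|\le C'(m+1)^4\varepsilon(\mathcal U)\quad\text{for all }m.$$
Put $\lambda_m=\lambda'_m+C'(m+1)^4\varepsilon$. Proposition 2.2 now gives the following.

**Proposition.** *The coefficients of the form $\lambda_m$ are integer polynomials in $m$, and $\lambda_m\in\mathcal C_n$ if and only if $m\notin S$.* ∎

Hence the set of integer points of $\mathcal C_n$ is not recursively enumerable. If $\mathcal C_n$ were semialgebraic, so would be the set of real $m$ with $\lambda_m\in\mathcal C_n$. Then $S$ would be finite or cofinite, which it is not. This proves Theorem 4.

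## 4. Preliminaries on wild algebras

**4.1.** A functor $H\colon\operatorname{mod}\Lambda\to\operatorname{mod}k$ is *coherent* if it is the cokernel of the map $\operatorname{Hom}(V,-)\to\operatorname{Hom}(U,-)$ induced by a homomorphism $U\to V$. If $W$ is the cokernel of this homomorphism, then
$$\dim H(Y)=[U,Y]-[V,Y]+[W,Y].\tag{6}$$
Coherent functors are closed under finite direct sums, and under kernels, cokernels and images of natural transformations [2].

A functor $I\colon\operatorname{mod}\Lambda\to\operatorname{mod}A$ is called coherent if its composite with the forgetful functor is coherent. In this case $\operatorname{Hom}_A(U,I-)$ is the kernel of a natural transformation between finite powers of $I$. It follows that composites of coherent functors are coherent.

**4.2.** We call $\Lambda$ *wild* if there is a $\Lambda$-$k\langle x,y\rangle$-bimodule, free of finite rank over $k\langle x,y\rangle$, such that tensoring with it sends indecomposable modules to indecomposable ones, and non-isomorphic indecomposables to non-isomorphic ones. Here infinite dimensional modules are allowed. By Drozd's theorem [10], in the form given in [3, Sections 22–27], every algebra which is not tame is wild in this sense.

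We also use Brenner's embedding (see [20, XIX.1]). For every finitely generated algebra $R$ there is a fully faithful functor from all $R$-modules to $k\langle x,y\rangle$-modules, given by a bimodule which is free of finite rank over $R$.

**Proposition.** *Let $\Lambda$ be wild and let $A$ be an algebra. There exist a coherent functor $I\colon\operatorname{mod}\Lambda\to\operatorname{mod}A$ and $\nu\ge1$ such that for every $A$-module $X$ there is a $\Lambda$-module $Y$ with $I(Y)\simeq X^\nu$.*

The proof occupies 4.3–4.6. For wild quivers and wild canonical algebras there is a shortcut: they admit a fully faithful exact functor $F\colon\operatorname{mod}A\to\operatorname{mod}\Lambda$, and one can take $I=\operatorname{Hom}(FA,-)$.

**4.3.** Let $R=k[x_1,x_2,x_3]$ and let $K$ be its field of fractions. Composing the two bimodules from 4.2, we get a $\Lambda$-$R$-bimodule $B$, free of finite rank over $R$. Since $K$ is an indecomposable $R$-module, $G=B\otimes_RK$ is an indecomposable, infinite dimensional $\Lambda$-module.

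The ring $\mathcal E=\operatorname{End}_\Lambda(G)$ contains $K$, so $G$ has finite length over $\mathcal E$. We use two properties of indecomposable modules of finite length over their endomorphism rings [7, Section 4].

(a) The ring $\mathcal E$ is local.

(b) Every $\mathcal E$-submodule of $G^l$ equals $\sigma(G)$ for a functor of the form
$$\sigma(Y)=\{(hu_1,\dots,hu_l)\mid h\in\operatorname{Hom}_\Lambda(U,Y)\},$$
where $U$ is finite dimensional and $u_1,\dots,u_l\in U$.

Statement (b) follows from its usual version, with $l=1$, by viewing $G^l$ as a module over the $l\times l$ matrices over $\Lambda$. The restriction of $\sigma$ to $\operatorname{mod}\Lambda$ is coherent.

**4.4.** Choose a simple $\mathcal E$-submodule $T\subset G$, and identify it with the division ring $\mathcal E/\operatorname{rad}\mathcal E$. This ring contains $K$ and is finite dimensional as a left $K$-space. Let $\varphi_i\colon T\to T$ be right multiplication by $x_i$. The maps $\varphi_1,\varphi_2,\varphi_3$ are $\mathcal E$-linear and commute.

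**Lemma.** *There is an integer $q$, equal to $1$ in characteristic zero and to a power of the characteristic otherwise, with the following property. Put $N_i=\varphi_i^q-x_i^q$. Then $T=T_0\oplus T_1\oplus T_2\oplus T_3$ for $K$-subspaces stable under all $N_i$, where $T_0\ne0$, all $N_i$ vanish on $T_0$, and $N_i$ is invertible on $T_i$ for $i=1,2,3$.*

*Proof.* We first choose $q$ so that $\operatorname{Ker}N_i^2=\operatorname{Ker}N_i$. In positive characteristic $N_i=(\varphi_i-x_i)^q$, and it suffices to take $q\ge\dim_KT$.

In characteristic zero $N_i(t)=tx_i-x_it$. Suppose that $c=N_i(t)\ne0$ and $N_i(c)=0$. Then $c$ commutes with $x_i$, so the commutator of $c^{-1}t$ and $x_i$ is $1$. Right multiplications by these two elements are $K$-linear operators on $T$ with commutator $\pm1$. Taking traces gives a contradiction.

Now put $T_1=N_1T$, $T_2=N_2(\operatorname{Ker}N_1)$, $T_3=N_3(\operatorname{Ker}N_1\cap\operatorname{Ker}N_2)$ and $T_0=\bigcap_i\operatorname{Ker}N_i$. The last space contains $1$. ∎

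**4.5.** Let $A_0=k[y_1,y_2,y_3]/(y_1,y_2,y_3)^2$.

**Lemma.** *Proposition 4.2 holds for $A=A_0$.*

*Proof.* By 4.3(b), there is $\sigma$ with
$$\sigma(G)=\{(t,\varphi_1^qt,\varphi_2^qt,\varphi_3^qt)\mid t\in T\}.$$
Choose a basis of $B$, and a $K$-basis of $T$ adapted to Lemma 4.4. Let $l=\dim_KT$, let $j$ be the matrix of the inclusion $T\subset G$, and let $\Psi_i$ be the matrix of $\varphi_i^q$.

There is $0\ne h\in R$ such that these matrices, a left inverse of $j$, and the inverses of the blocks $N_i|_{T_i}$ have entries in $R_h$. We claim that, after replacing $h$ by a multiple,
$$\sigma(B\otimes_RZ)=\{(jv,j\Psi_1v,j\Psi_2v,j\Psi_3v)\mid v\in Z^l\}\tag{7}$$
for all $R_h$-modules $Z$.

Indeed, the left side is the image under one fixed matrix over $R$ of the kernel of another. After inverting an element of $R$, the latter matrix is equivalent to a diagonal matrix with entries $0$ and $1$. So the left side is the image of a fixed matrix over $R_h$. Over $K$, this matrix has the same column space as the matrix on the right side. Each is therefore a right multiple of the other, and this remains true over $R_h$ once the denominators are inverted. This proves (7).

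Choose $\alpha\in k^3$ with $h(\alpha)\ne0$. For a $\Lambda$-module $Y$ put
$$\sigma'(Y)=\{(v,v_1-\alpha_1^qv,\,v_2-\alpha_2^qv,\,v_3-\alpha_3^qv)\mid(v,v_1,v_2,v_3)\in\sigma(Y)\},$$
$$I_0(Y)=\{(v,v_1,v_2,v_3)\in\sigma'(Y)\mid(v_i,0,0,0)\in\sigma'(Y)\text{ for }i=1,2,3\}.$$
The rule $y_i(v,v_1,v_2,v_3)=(v_i,0,0,0)$ makes $I_0$ a coherent functor to $\operatorname{mod}A_0$.

Embed $k[y_1,y_2,y_3]$ into $R$ by $y_i=(x_i-\alpha_i)^q=x_i^q-\alpha_i^q$. Then $R$ is free of rank $q^3$ over this subring. For an $A_0$-module $X$ put $Z=R\otimes_{k[y_1,y_2,y_3]}X$. This module is finite dimensional and supported at $\alpha$, so it is an $R_h$-module.

By (7), $I_0(B\otimes_RZ)$ is the subspace of $Z^l$ annihilated by all products of two of the operators $\Psi_i-\alpha_i^q=N_i+y_i$, and these operators give its $A_0$-structure. On the block corresponding to $T_i$, $i\ge1$, the operator $N_i+y_i$ is invertible, because $y_i$ is nilpotent and commutes with $N_i$. So this block contributes nothing. On the block corresponding to $T_0$ the operators are $y_1,y_2,y_3$. Hence $I_0(B\otimes_RZ)\simeq X^\nu$ with $\nu=q^3\dim_KT_0$. ∎

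**4.6.** We finish the proof of Proposition 4.2. Compose Brenner's embedding for $A$ with the functor sending a $k\langle x,y\rangle$-module $V$ to the representation $(1,x,y\colon V\to V)$ of $\Theta$. This gives a fully faithful functor $F$ from $\operatorname{mod}A$ to the representations of $\Theta$.

For an $A_0$-module $W$, let $I_1(W)$ be the representation $(y_1,y_2,y_3\colon W/\operatorname{rad}W\to\operatorname{rad}W)$ of $\Theta$. The functor $I_1$ is coherent. The first map of $FX$ is surjective. Hence $FX\simeq I_1(W)$, where $W$ is the direct sum of the two spaces of $FX$, with the $y_i$ acting by the three maps.

Since $\operatorname{Hom}(FA,FX)\simeq X$ as $A$-modules, the functor $I=\operatorname{Hom}(FA,I_1I_0-)$ has the required property. ∎

## 5. Proofs of Theorems 1 and 3

In this section $\Lambda$ is a fixed wild algebra.

**5.1.** Let $n$ be as in 3.2, and let $A$ be the path algebra of the quiver with arrows $i\to0$ for $i=1,\dots,n$. The images of the arrows in an $A$-module form an arrangement, and every arrangement arises in this way. Sums of these images are coherent functors.

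Let $I$ be as in Proposition 4.2, and let $\phi_m(Y)$ be the value of $\lambda_m$ on the arrangement of $I(Y)$. Forms are additive on direct sums, so Propositions 3.4 and 4.2 give
$$\phi_m(Y)\ge0\text{ for all }\Lambda\text{-modules }Y\iff m\notin S.\tag{8}$$
By (6), $\phi_m$ is a combination of finitely many fixed functions $[U,-]$, whose coefficients are integer polynomials in $m$.

**5.2.** It remains to make the dimension vectors equal. For an indecomposable injective module $J$ put
$$\mu_J=[J,-]-[J/\operatorname{soc}J,-].$$
A map starting at $J$ either kills the socle or is a split monomorphism. Thus $\mu_J$ is $1$ on $J$ and $0$ on all other indecomposable modules.

The function $\psi_m=\phi_m-\sum_J\phi_m(J)\mu_J$ vanishes on the injective modules and agrees with $\phi_m$ on the remaining indecomposables. It has the form
$$\psi_m=\sum_{i=1}^sc_i(m)\,[M_i,-]$$
for fixed modules $M_1,\dots,M_s$ and integer polynomials $c_i$. Put
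$$M(m)=\bigoplus_iM_i^{\max(-c_i(m),0)},\qquad N(m)=\bigoplus_iM_i^{\max(c_i(m),0)}.$$
Then $\psi_m=[N(m),-]-[M(m),-]$. As $\psi_m$ vanishes on injectives, $M(m)$ and $N(m)$ have the same dimension vector. By (8) and 1.1(a),
$$m\notin S\iff M(m)\le_{\hom}N(m)\ \text{ and }\ \phi_m(J)\ge0\text{ for all }J .$$
The last condition consists of finitely many polynomial inequalities in $m$ with integer coefficients. Hence, if the set in Theorem 3 were recursively enumerable, so would be $\mathbb N\setminus S$. This proves the first assertion of Theorem 3.

**5.3.** The algebra $\Lambda$ and the modules $M_i$ are defined over a finitely generated subfield $k_0\subset k$. Arithmetic in $k_0$ is effective. By the Nullstellensatz and Buchberger's algorithm, one can decide whether a finite system of polynomial equations and inequations over $k_0$ has a solution in $k$.

Let $M=\bigoplus M_i^{a_i}$ and $N=\bigoplus M_i^{b_i}$. The existence of a module $X$ of a given dimension with $[X,M]>[X,N]$ is expressed by a finite disjunction of such systems. A computable bound on the dimension of $X$ would therefore make the set in Theorem 3 decidable. This proves the second assertion of Theorem 3. ∎

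**5.4.** Finally we prove Theorem 1. Let $M$ and $N$ be as in 5.3, with the same dimension vector. By 1.1(b), we have $M^r\le_{\mathrm{vdeg}}N^r$ for some $r\ge1$ if and only if there exist $r\ge1$, modules $X$ and $Z$, and an exact sequence
$$0\to Z\to Z\oplus M^r\oplus X\to N^r\oplus X\to0 .$$
For fixed $r$, $\dim_kX$ and $\dim_kZ$, this is the solvability of a system of polynomial equations over $k_0$. Its unknowns are the module structures on $X$ and $Z$, the two homomorphisms, and one-sided linear inverses of them.

Consequently, the pairs $(\mathbf a,\mathbf b)$ for which $M^r\le_{\mathrm{vdeg}}N^r$ for some $r$ form a recursively enumerable set. By 1.1 it is contained in the set from Theorem 3, which is not recursively enumerable. So the inclusion is strict, and any pair in the difference gives the modules required in Theorem 1. ∎
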